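\documentclass[11pt]{amsart}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage{amsmath,amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\Hy}{\mathbb{H}}
\newcommand{\Ek}{\mathbb{E}^3(\kappa,\tau)}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Elliptic Weingarten spheres in $\Ek$ are rotational}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 53A10; Secondary 53C42, 35J60}

\begin{abstract}
Let $M$ be a simply connected homogeneous three-manifold with four-dimensional isometry group. We prove that every elliptic Weingarten sphere immersed in $M$ is rotational. G\'alvez and Mira had obtained this under a curvature bound on a certain rotational solution. Our result holds for $C^2$ spheres and for all locally Lipschitz elliptic curvature equations that are invariant under the orientation preserving isometries of $M$. We also determine which uniformly elliptic Weingarten equations have a spherical solution. Finally, we show that invariance under the identity component of the isometry group is not enough: $\Sp^2\times\R$ contains non-rotational spheres whose mean curvature is a smooth positive function of their angle function.
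\end{abstract}

\maketitle

\section{Introduction}

The mean curvature $H$ and the extrinsic curvature $K_e$ of an \emph{elliptic Weingarten surface} are tied by an equation $H=\phi(H^2-K_e)$, with $\phi$ smooth on $[0,\infty)$ and $4t\phi'(t)^2<1$. In a space form, an immersed sphere with this property is round, by the work of Hopf \cite{Ho}, Hartman and Wintner \cite{HW} and Chern \cite{Ch}.

The next ambient spaces in order of symmetry are the homogeneous manifolds $M=\Ek$. They fiber over the simply connected surface of curvature $\kappa$, and their fibers are tangent to a unit Killing field $\xi$. Abresch and Rosenberg \cite{AR1,AR2} proved that constant mean curvature spheres in $M$ are rotational. This led to the following question, as formulated in \cite{GM2}.

\medskip
\noindent{\bf Problem (P):} \emph{Must an elliptic Weingarten sphere immersed in $\Ek$ be rotational?}
\medskip

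For constant $K_e>0$ in the product spaces, the answer was given by Espinar, G\'alvez and Rosenberg \cite{EGR}. The strongest result we know of is due to G\'alvez and Mira \cite[Theorem 1.6]{GM2}. It deals with \emph{general Weingarten equations}
\begin{equation}\label{gw}
H=\phi(H^2-K_e,\nu^2),\qquad \phi=\phi(t,v)\in C^\infty([0,\infty)\times[0,1]),\quad 4t\phi_t^2<1,
\end{equation}
where $\nu=\langle N,\xi\rangle$ is the \emph{angle function} of the surface and $N$ is its unit normal. They proved that spheres satisfying \eqref{gw} are rotational, provided that the inextendible rotational solution meeting its axis orthogonally has bounded second fundamental form. This settles Problem (P) in $\Hy^2\times\R$, and in every $\Ek$ when $K_e$ is a positive constant or $\phi$ lies between two positive constants. They also showed that the curvature bound can fail \cite[Section 8]{GM2}.

We remove that hypothesis, and so answer Problem (P) in full.

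\begin{theorem}\label{t:P}
Every sphere immersed in $\Ek$ that satisfies an equation \eqref{gw} is rotational. In particular, so is every elliptic Weingarten sphere.
\end{theorem}

Relations that are not symmetric in the principal curvatures, such as $\kappa_1+2\kappa_2=3$, give equations that are not differentiable at umbilics. They were treated in $\R^3$ in \cite{GM1,GMT}, and left aside in \cite[Remark 3.1]{GM2}. Our method covers them too.

\begin{theorem}\label{t:ns}
Let $W(k_1,k_2,v)$ be of class $C^1$ on $\{k_1\ge k_2\}\times[0,1]$, with $W_{k_1},W_{k_2}>0$. A $C^2$ sphere immersed in $\Ek$ whose principal curvatures $\kappa_1\geq\kappa_2$ satisfy $W(\kappa_1,\kappa_2,\nu^2)=0$ is rotational.
\end{theorem}

For uniformly elliptic equations we can also decide when the sphere exists.

\begin{theorem}\label{t:ex}
Assume that $\sup 4t\phi_t^2<1$ in \eqref{gw}, and let $c=c(\nu)$ be the unique solution of $c/2=\phi(c^2/4+\tau^2,\nu^2)$. Some immersed sphere in $\Ek$ satisfies \eqref{gw} if and only if either $\kappa>0$, or
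\[
P(\nu):=c(\nu)^2+\kappa(1-\nu^2)+4\tau^2\nu^2>0\qquad\text{for all }\nu\in[0,1].
\]
\end{theorem}

For constant mean curvature this is the known condition $4H^2+\kappa>0$. For equations $H=\phi(\nu^2)$, existence conditions were found by Bueno \cite{B1,B2}.

We now state the main theorem, from which Theorems \ref{t:P} and \ref{t:ns} follow. Let $S=-\bar\nabla N$ be the shape operator of an oriented surface, and let $T=\xi-\nu N$. A positive orthonormal tangent frame identifies $T$ with a complex number, so that $(T,\nu)\in\Sp^2\subset\C\times\R$. It identifies the traceless part of $S$ with $q=(S_{11}-S_{22})/2+iS_{12}$, and $|q|^2=H^2-K_e$. An \emph{invariant elliptic equation} is a relation
\begin{equation}\label{eq}
H=\Phi(T,\nu,q),
\end{equation}
where $\Phi:\Sp^2\times\C\to\R$ is locally Lipschitz and satisfies:
\begin{enumerate}
\item[(I)] $\Phi(e^{it}T,\nu,e^{2it}q)=\Phi(T,\nu,q)=\Phi(T,-\nu,q)$ for all $t\in\R$.
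\item[(E)] For each $R>0$ there is $\mu<1$ such that $|\Phi(T,\nu,q)-\Phi(T,\nu,q')|\le\mu|q-q'|$ whenever $|q|,|q'|\le R$.
\end{enumerate}
Condition (I) says that \eqref{eq} does not depend on the frame and is preserved by the orientation preserving isometries of $M$. Condition (E) is ellipticity. If $\mu$ does not depend on $R$, the equation is \emph{uniformly elliptic}. Equation \eqref{gw} is the case $\Phi=\phi(|q|^2,\nu^2)$.

\begin{theorem}\label{main}
Let $\Sigma$ be a $C^2$ sphere immersed in $M=\Ek$ that satisfies an invariant elliptic equation. Then:
\begin{enumerate}
\item $\Sigma$ is rotational.
\item Every $C^2$ immersed sphere that satisfies the same equation is congruent to $\Sigma$.
\item Either $\Sigma$ is a slice of $\Sp^2(\kappa)\times\R$, or it consists of two rotational graphs with common boundary, exchanged by a half-turn about a horizontal geodesic. In the second case $\nu$ decreases strictly from $1$ to $-1$ along the profile curve.
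\item $\Sigma$ is embedded if $\tau=0$, and also if $\kappa\le0$ and $H$ has no zeros.
\end{enumerate}
\end{theorem}

We add some comments. By item (1), an equation \eqref{gw} for which the curvature bound of \cite{GM2} fails has no spherical solution. Some restriction is needed in item (4), see Remark \ref{r:emb}. The theorem includes the cases $\kappa=4\tau^2$, that is, $\R^3$ and the round $\Sp^3$ with a chosen unit Killing field; there, only isometries that preserve $\pm\xi$ are considered.

The evenness in $\nu$ required by (I) comes from the half-turns about horizontal geodesics. It is natural to ask if invariance under the identity component of the isometry group would suffice. The answer is negative.

\begin{theorem}\label{t:cex}
For every sufficiently large integer $m$ there exist a positive function $\phi\in C^\infty([-1,1])$ and a smooth immersed sphere in $\Sp^2\times\R$ with $H=\phi(\nu)$ that has $m$-fold dihedral symmetry and is not rotational.
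\end{theorem}

We do not know whether such examples exist in the other $\Ek$ spaces.

The proof of Theorem \ref{main} starts from a simple observation. A given sphere has bounded curvature, so the equation can be cut off outside its range of curvatures and made uniformly elliptic (Section \ref{s:pre}). In Section \ref{s:can} we show that the rotational solution of a uniformly elliptic equation never degenerates. Either it is an entire graph, or its shape operator is a Lipschitz function $A$ of the tangent plane, defined on all planes. For this we make quantitative the comparison with cones of \cite[Lemma 4.4]{GM2}.

In Section \ref{s:proof} we prove that $S-A$ vanishes on $\Sigma$. The idea of studying this tensor is due to G\'alvez and Mira \cite{GM1}. Their index computation needs more regularity than we have, and we replace it by a duality argument (Section \ref{s:van}). That argument is modelled on the automatic transversality theorem of Hofer, Lizan and Sikorav \cite{HLS}. It uses the Bers--Nirenberg representation, which was applied to uniqueness of spheres in \cite{GWZ,GMT}. Theorems \ref{t:ex} and \ref{t:cex} are proved in Sections \ref{s:ex} and \ref{s:cex}.

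\section{Homogeneous manifolds and invariant equations}\label{s:pre}

\subsection{The ambient spaces}
Throughout, $\delta:=\kappa/4-\tau^2$. We use the standard coordinate model of $M$ (see \cite{D} or \cite[Section 2.1]{GM2}). In cylindrical coordinates $(\rho,\varphi,x_3)$ its metric is
\begin{equation}\label{metric}
\lambda^2(d\rho^2+\rho^2d\varphi^2)+(dx_3-\tau\lambda\rho^2d\varphi)^2,\qquad\lambda=(1+\kappa\rho^2/4)^{-1}>0,
\end{equation}
and $\xi=\partial_{x_3}$. For $\kappa\le0$ the model is all of $M$, which is diffeomorphic to $\R^3$. For $\kappa>0$ it is the universal cover of the complement of the fiber antipodal to the axis $\{\rho=0\}$.

Let $\cG$ be the group of orientation preserving isometries that preserve $\xi$ up to sign. It contains the vertical translations, the rotations about the fibers, and the half-turns about horizontal geodesics, which reverse $\xi$. It acts transitively on the oriented tangent planes with a given value of $|\nu|$. By (I), it maps solutions of \eqref{eq} to solutions.

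\subsection{Structure equations}
Let $J=N\times\cdot\,$. An oriented surface in $M$ satisfies \cite{D}
\begin{gather}
\nabla_XT=\nu(SX-\tau JX),\qquad d\nu(X)=-\langle SX-\tau JX,T\rangle,\label{str}\\
d^\nabla S(X,X'):=(\nabla_XS)X'-(\nabla_{X'}S)X=4\delta\nu\big(\langle X',T\rangle X-\langle X,T\rangle X'\big).\label{cod}
\end{gather}
On a $C^2$ surface, \eqref{str} holds pointwise. Equation \eqref{cod} holds in the sense of distributions, as one sees by approximating the immersion in $C^2$ by smooth ones.

Write $\nu=\cos\theta$ with $\theta\in[0,\pi]$. Where $T\ne0$, let $e_1=T/|T|$ and $e_2=Je_1$. Then \eqref{str} reads
\begin{equation}\label{frame}
d\theta(X)=\langle SX-\tau JX,e_1\rangle,\qquad\langle\nabla_Xe_1,e_2\rangle=\cot\theta\,\langle SX-\tau JX,e_2\rangle .
\end{equation}

\subsection{Reduction to uniformly elliptic equations}

\begin{lemma}\label{l:cut}
Any finite set of compact $C^2$ solutions of an invariant elliptic equation satisfies a common invariant, uniformly elliptic equation.
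\end{lemma}

\begin{proof}
Choose $R$ with $|q|\le R$ on these surfaces. Let $\Pi$ be the nearest point projection of $\C$ onto $\{|q|\le R\}$. It is $1$-Lipschitz and commutes with rotations. So $\Phi(T,\nu,\Pi(q))$ has the required properties.
\end{proof}

Given $(T,\nu)$, call a symmetric endomorphism of the tangent plane \emph{admissible} if it satisfies \eqref{eq} in place of $S$. We write $\sigma^0$ for the traceless part of $\sigma$, and use the Hilbert--Schmidt norm.

\begin{lemma}\label{l:ell}
Let \eqref{eq} be uniformly elliptic with constant $\mu$, and let $\Lambda=\frac{1+\mu}{1-\mu}$.
\begin{enumerate}
\item Given a symmetric $S_0$ and a unit vector $e$, there is exactly one $x\in\R$ such that $S_0+x\,e\otimes e$ is admissible. It is a locally Lipschitz function of $(S_0,T,\nu)$.
\item The difference $\sigma$ of two admissible endomorphisms satisfies $|\tr\sigma|\le\sqrt2\,\mu|\sigma^0|$.
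\item If this difference is $x\,e\otimes e-x'e'\otimes e'$ with $|e|=|e'|=1$, then either $x=x'=0$ or $\Lambda^{-1}\le x/x'\le\Lambda$.
\end{enumerate}
\end{lemma}

\begin{proof}
Along the line in (1), $H-\Phi$ increases with slope at least $(1-\mu)/2$. Item (2) restates (E). In (3) it gives $|x-x'|\le\mu(|x|+|x'|)$.
\end{proof}

\section{A vanishing theorem on the two-sphere}\label{s:van}

We will use the following form of the representation theorem of Bers and Nirenberg \cite{BN}.

\begin{lemma}\label{l:BN}
Let $f\in W^{1,2}_{\rm loc}$ be a complex function on a planar domain, with $|f_{\bar z}|\le\mu|f_z|+C|f|$ almost everywhere and $\mu<1$. Then $f$ is continuous. Either $f\equiv0$, or its zeros are isolated and have positive index.
\end{lemma}

Indeed, write $f_{\bar z}=af_z+bf$ with $|a|\le\mu$ and $|b|\le C$. Locally, $w_{\bar z}=aw_z+b$ has a solution $w\in W^{1,\ell}$ for some $\ell>2$. Then $e^{-w}f\in W^{1,2}_{\rm loc}$ solves a Beltrami equation, so it is a holomorphic function of an orientation preserving homeomorphism; see \cite[Chapter 5]{AIM}.

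\begin{proposition}\label{p:van}
Let $\sigma$ be a continuous symmetric bilinear form on a two-sphere with a $C^1$ Riemannian metric. Suppose that the distribution $d^\nabla\sigma$ is a bounded function, and that for some constants $\mu<1$ and $C$,
\begin{equation}\label{hyp}
|\tr\sigma|\le\sqrt2\,\mu|\sigma^0|,\qquad|d^\nabla\sigma|\le C|\sigma|\quad\text{a.e.}
\end{equation}
Then $\sigma=0$.
\end{proposition}

\begin{proof}
Up to the value of the constants, the first inequality is equivalent to $\det\sigma\le-\ep|\sigma|^2$ with $\ep>0$. A change of metric alters $d^\nabla\sigma$ by a term of size $O(|\sigma|)$. So we may assume that the metric $g$ is the round one.

Write $\sigma=\sigma^0+ag$, so that $|a|\le\mu|\sigma^0|/\sqrt2$. The one-form $\omega=\dv\sigma^0-da$ has the same components as $d^\nabla\sigma$, up to order and sign. Hence $|\omega|\le C|\sigma^0|$, with a new $C$.

For a vector field $X$, let $\cD_0X$ be the traceless symmetric part of $\nabla X$, and let $\cD_1X=\nabla X-\cD_0X$. Define
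\[
\cD X=\cD_0X-\big(a\dv X-\omega(X)\big)\frac{\sigma^0}{|\sigma^0|^2},
\]
where the last term is taken to be zero at the zeros of $\sigma$. Since $|\dv X|\le\sqrt2|\cD_1X|$,
\begin{equation}\label{pert}
|\cD X-\cD_0X|\le\mu|\cD_1X|+C|X|.
\end{equation}
So $\cD$ is a bounded operator from $W^{1,2}$ vector fields to $L^2$ traceless symmetric tensors. Testing the definition of $\omega$ against $X$ gives
\begin{equation}\label{orth}
\int\langle\sigma^0,\cD X\rangle=0\qquad\text{for all }X\in W^{1,2}.
\end{equation}
It therefore suffices to prove that $\cD$ is onto.

We first compute its index. The Ricci identity gives
\[
\|\cD_1X\|_2^2-\|\cD_0X\|_2^2=\int\big((\dv X)^2-\tr(\nabla X\circ\nabla X)\big)=\|X\|_2^2 .
\]
Put $\cD^t=(1-t)\cD_0+t\cD$ for $t\in[0,1]$. By \eqref{pert} and this identity,
\[
(1-\mu)\|\cD_0X\|_2\le\|\cD^tX\|_2+(C+1)\|X\|_2 .
\]
Thus $\|X\|_{W^{1,2}}\le C'(\|\cD^tX\|_2+\|X\|_2)$. By Rellich's theorem, each $\cD^t$ has closed range and finite-dimensional kernel. The index is constant along a norm-continuous path of such operators \cite[Chapter IV, \S5]{K}. The kernel of $\cD_0$ consists of the conformal vector fields and has dimension $6$. Its cokernel consists of the holomorphic quadratic differentials and is trivial. So $\cD$ has index $6$.

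Now let $X\ne0$ lie in the kernel of $\cD$. In a conformal coordinate, $X$ is a complex function $f$ with $|\cD_0X|=\sqrt2|f_{\bar z}|$ and $|\cD_1X|=\sqrt2|f_z|+O(|f|)$. By \eqref{pert} and Lemma \ref{l:BN}, $X$ is continuous, with isolated zeros of positive index. By the Poincar\'e--Hopf theorem it has at most two zeros. So evaluation at three fixed points is injective on $\ker\cD$, and $\dim\ker\cD\le6$. As the index is $6$, $\cD$ is onto. Then \eqref{orth} gives $\sigma^0=0$, and hence $\sigma=0$.
\end{proof}

\begin{remark}
For a sphere in $\R^3$ and $\sigma=S-c\,{\rm Id}$, with $c$ constant, this gives the quasiconformal Hopf theorem of \cite{GMT} for $C^2$ immersions. In \cite{GMT} it is proved for smooth ones.
\end{remark}

\section{The canonical rotational example}\label{s:can}

In this section \eqref{eq} is invariant and uniformly elliptic. We put $\alpha=\Phi(0,1,0)$.

\subsection{Rotational graphs}
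The fields $E_1=\lambda^{-1}\partial_\rho$, $E_2=(\lambda\rho)^{-1}\partial_\varphi+\tau\rho\,\xi$ and $E_3=\xi$ form a positive orthonormal frame for \eqref{metric}. The rotation field is $Y=\partial_\varphi=\lambda\rho(E_2-\tau\rho E_3)$. Let
\[
U=Y/|Y|,\qquad p=\rho/\sqrt{1+\tau^2\rho^2}.
\]
Then $1+\delta p^2=(1-\tau^2p^2)/\lambda>0$, and
\begin{equation}\label{Y}
|Y|=\frac p{1+\delta p^2},\qquad\langle U,\xi\rangle=-\tau p,\qquad\bar\nabla p=(1+\delta p^2)\,U\times\xi .
\end{equation}

Consider a graph $x_3=h(\rho)$ with its upward normal. Let $(V,U,N)$ be a positive orthonormal frame along it, and let $y=\langle V,\xi\rangle$. Then
\begin{equation}\label{T}
T=yV-\tau pU,\qquad y^2+\tau^2p^2+\nu^2=1,\qquad\frac{dh}{d\rho}=\frac{\lambda y}{\nu\sqrt{1-\tau^2p^2}} .
\end{equation}
By \eqref{Y}, $V(p)=\nu(1+\delta p^2)$ and $N(p)=-y(1+\delta p^2)$. In the frame $(V,U)$,
\begin{equation}\label{S}
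S=\begin{pmatrix}k_1&-\tau\delta p^2\\-\tau\delta p^2&k_2\end{pmatrix},\qquad k_2=y\Big(\frac1p-\delta p\Big).
\end{equation}
Indeed, $k_2=-N(\log|Y|)$. The off-diagonal entry is $\langle\bar\nabla_VY,N\rangle/|Y|$. It depends only on the point of $M$, because $\bar\nabla Y$ is skew. Its value follows from $d\nu(U)=0$ and \eqref{str}, applied to a graph with $y\neq0$.

The integral curves of $V$ are geodesics of the graph. If $s$ is their arc length, \eqref{str} gives
\begin{equation}\label{ode}
p'=\nu(1+\delta p^2),\qquad y'=\nu k_1,\qquad\nu'=-D,\qquad D:=yk_1+\tau^2p(1+\delta p^2).
\end{equation}
By Lemma \ref{l:ell}(1), equation \eqref{eq} determines $k_1$ as a locally Lipschitz function on the phase space
\[
\mathcal P=\{(p,y,\nu):\ y^2+\tau^2p^2+\nu^2=1,\ p>0,\ 1+\delta p^2>0\}.
\]
So \eqref{ode} is a locally Lipschitz vector field on $\mathcal P$. Conversely, each of its solutions with $\nu>0$ defines through \eqref{T} a rotational graph that satisfies \eqref{eq}.

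\subsection{Existence near the axis}

\begin{lemma}\label{l:axis}
There is a $C^2$ rotational graph over a small disk that satisfies \eqref{eq}, and on which $u=y/p$ and $k_1$ are Lipschitz functions of $p$, both equal to $\alpha$ at $p=0$.
\end{lemma}

\begin{proof}
In terms of $u$, the system becomes
\[
p\,\frac{du}{dp}=f(p,u):=\frac{k_1}{1+\delta p^2}-u,
\]
where $k_1$ is determined by \eqref{eq} from $T=p(u-i\tau)$, $\nu=\sqrt{1-|T|^2}$, $k_2=u(1-\delta p^2)$ and the off-diagonal entry $-\tau\delta p^2$. Thus $f$ is Lipschitz near $(0,\alpha)$, say with constant $L$, and $f(0,\alpha)=0$. By Lemma \ref{l:ell}(3), $k_1$ decreases with $k_2$ at a rate at least $1/\Lambda$. On the other hand $\partial_u(T,\nu)=O(p)$. Hence $\partial_uf\le-1$ almost everywhere near $(0,\alpha)$.

It follows that $f\le0$ on the line $u=\alpha+Lp$, and $f\ge0$ on the line $u=\alpha-Lp$. So the solution with $u(1/n)=\alpha$ stays in the wedge $|u-\alpha|\le Lp$, for $p$ between $1/n$ and a fixed small number. In this wedge $|du/dp|=|f|/p$ is bounded. A subsequence converges to a Lipschitz solution with $u(0)=\alpha$. By \eqref{T}, both $h_\rho/\rho$ and $h_{\rho\rho}$ tend to $\alpha$ at the axis, so the graph is $C^2$.
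\end{proof}

We continue this solution of \eqref{ode} to the maximal interval $(0,s_*)$ on which $\nu>0$, and call the resulting graph $\cS^+$. If $\alpha=\tau=0$, we take $u\equiv0$, and $\cS^+$ is horizontal. Otherwise
\begin{equation}\label{sin}
\sin\theta=p\sqrt{u^2+\tau^2},\qquad\frac{d\sin\theta}{dp}\to\sqrt{\alpha^2+\tau^2}>0\quad\text{as }p\to0 .
\end{equation}
In that case we fix a small $s_0>0$ such that $D>0$ on $(0,s_0]$.

\subsection{Monotonicity of the angle function}
For $\nu\in[0,1)$, let $c=c(\nu)$ be the number for which
\[
S^*=\begin{pmatrix}0&-\tau\\-\tau&c\end{pmatrix}\qquad\text{in the frame }(e_1,e_2)
\]
is admissible. It is locally Lipschitz in $\nu$. For equation \eqref{gw} it is the function in Theorem \ref{t:ex}. Define
\begin{equation}\label{Z}
B=(1-\nu^2)\Big(\frac1p-\delta p\Big)-2\tau^2p,\qquad Z=y\,c(\nu)-B .
\end{equation}

\begin{lemma}\label{l:DZ}
At every point of $\mathcal P$ with $0\le\nu<1$, either $D=Z=0$ and $y\ne0$, or $\Lambda^{-1}\le D/Z\le\Lambda$.
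\end{lemma}

\begin{proof}
If $y=0$, then $\tau\ne0$ and $D=Z=\tau^2p(1+\delta p^2)>0$. Assume $y\ne0$. By \eqref{T} and \eqref{S}, $ST+\tau JT=DV$. So $S-(D/y)V\otimes V$ sends $e_1$ to $-\tau e_2$, as $S^*$ does. Its trace is $k_1+k_2-D/y=B/y$. Hence
\[
S-S^*=\frac Dy\,V\otimes V-\frac Zy\,e_2\otimes e_2,
\]
and Lemma \ref{l:ell}(3) applies.
\end{proof}

\begin{lemma}\label{l:mon}
Let $(\alpha,\tau)\ne(0,0)$. For every $p_1$ with $1+\delta p_1^2>0$ there is $\ep_1>0$ such that $-\nu'\ge\ep_1\nu$ for all $s\in[s_0,s_*)$ with $p(s)\le p_1$. In particular $\nu'<0$ on $(0,s_*)$.
\end{lemma}

\begin{proof}
Let $\mathcal K\subset\mathcal P$ be the compact set where $p(s_0)\le p\le p_1$ and $0\le\nu\le\nu(s_0)$. Differentiating \eqref{Z}, we obtain almost everywhere, while the solution is in $\mathcal K$,
\begin{equation}\label{Zp}
Z'=\nu\,\mathcal E+O(|D|),\qquad\mathcal E:=k_1c+(1+\delta p^2)\Big((1-\nu^2)\frac{1+\delta p^2}{p^2}+2\tau^2\Big).
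\end{equation}
The error term comes from the explicit dependence of $Z$ on $\nu$.

At a point with $Z=0$, Lemma \ref{l:DZ} gives $y\ne0$, $c=B/y$ and $k_1=-\tau^2p(1+\delta p^2)/y$. Substituting these values, and using $y^2+\tau^2p^2=1-\nu^2$, we find
\[
\mathcal E=\frac{(1-\nu^2)^2(1+\delta p^2)^2}{p^2y^2}>0 .
\]
By compactness there are $\ep,C>0$ such that
\begin{equation}\label{E}
\mathcal E\ge\ep-C|Z|\qquad\text{on }\mathcal K .
\end{equation}

We have $Z(s_0)>0$. As long as $Z>0$ and $p\le p_1$, the function $\nu$ decreases and the solution stays in $\mathcal K$. There, \eqref{Zp}, \eqref{E} and Lemma \ref{l:DZ} give
\[
(Z/\nu)'\ge Z'/\nu\ge\ep-C'Z/\nu .
\]
Hence $Z/\nu\ge\min\{(Z/\nu)(s_0),\ep/C'\}>0$. So $Z$ never reaches zero, and the claim follows from $-\nu'=D\ge Z/\Lambda$.
\end{proof}

\subsection{Global behavior}

\begin{proposition}\label{p:can}
The graph $\cS^+$ is contained in a complete, simply connected, rotational $C^2$ solution $\cS$ of \eqref{eq}, of one of the following types.
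\begin{enumerate}
\item[(a)] $\cS$ is an entire graph and $\kappa\le0$, or $\cS$ is a slice of $\Sp^2(\kappa)\times\R$.
\item[(b)] $\cS=\cS^+$, $s_*=\infty$, $p$ is bounded, and $\nu$ decreases to $0$.
\item[(c)] $\cS$ is a sphere, formed by the closure of $\cS^+$ and its image under a half-turn about a horizontal geodesic.
\end{enumerate}
In cases {\rm(b)} and {\rm(c)}, the matrix of the shape operator of $\cS^+$ in the frame $(e_1,e_2)$ extends to a Lipschitz function $A(\theta)$ of $\theta\in[0,\pi/2]$, with $A(0)=\alpha\,{\rm Id}$.
\end{proposition}

\begin{proof}
If $\alpha=\tau=0$ we are in case (a). Assume otherwise, and let $p_*$ be the limit of the increasing function $p$ as $s\to s_*$.

\smallskip
\emph{Case 1: $p_*=\infty$ or $1+\delta p_*^2=0$.} If $\kappa\le0$, this says that $\cS^+$ is an entire graph. If $\kappa>0$ and $\tau\ne0$ it cannot happen, because $\tau^2p^2\le1$ gives $1+\delta p^2\ge\min\{1,\kappa/(4\tau^2)\}$.

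Suppose that $\kappa>0$ and $\tau=0$. Then $\delta>0$ and $p\to\infty$, while $y^2=1-\nu^2$ increases. So $yk_2\le-\ep p$ for large $p$ and some $\ep>0$. Compare $S$ with the admissible diagonal matrix that has $k_2=0$, whose other entry is bounded. Lemma \ref{l:ell}(3) gives $yk_1\ge\ep'p$ for large $p$. Therefore
\[
\frac{d(y^2)}{dp}=\frac{2yk_1}{1+\delta p^2}\ge\frac{\ep''}p ,
\]
which contradicts $y^2\le1$.

\smallskip
\emph{Case 2: $p_*<\infty$ and $1+\delta p_*^2>0$.} Now the solution stays in a compact subset of $\mathcal P$ for $s\ge s_0$, and Lemma \ref{l:mon} gives $-\nu'\ge\ep_1\nu$ on all of $[s_0,s_*)$. Hence $\nu\to0$: by this inequality if $s_*=\infty$, and by maximality if $s_*<\infty$. Moreover, by \eqref{ode},
\[
|p'|+|y'|\le C\nu\le C|\nu'|/\ep_1 .
\]
So $p$ and $y$ are Lipschitz functions of $\theta\in[\theta(s_0),\pi/2)$. The same then holds for the matrix \eqref{S} and for the direction of $T$ in the frame $(V,U)$, and thus for $A$. Near $\theta=0$, the Lipschitz property of $A$ follows from Lemma \ref{l:axis} and \eqref{sin}, since $T$ has the direction of $uV-\tau U$.

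If $s_*=\infty$, then $\cS^+$ is complete and we are in case (b). Let $s_*<\infty$, and let $\gamma$ be an integral curve of $V$. The shape operator has a limit at $s_*$, so $\gamma$ extends as a $C^2$ curve in $M$ to $[0,s_*]$. At $\gamma(s_*)$ we have $Y\ne0$ by \eqref{Y}, and $N$ is horizontal and orthogonal to $Y$. So the geodesic tangent to $N$ there projects to a radial geodesic of the base, and meets the rotation axis orthogonally. This remains true if $\gamma(s_*)$ lies on the antipodal fiber of a Berger sphere, where all horizontal geodesics are radial.

The half-turn $\mathcal R$ about this geodesic reverses $Y$ and $\xi$. At $\gamma(s_*)$ it reverses $V$ and fixes $N$. Since $\bar\nabla_{\gamma'}\gamma'=k_1N$, the formula $\gamma(s_*+s)=\mathcal R\gamma(s_*-s)$ extends $\gamma$ as a $C^2$ curve. Rotating it we obtain the sphere in (c), which satisfies \eqref{eq} by (I).
\end{proof}

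We call $\cS$ the \emph{canonical example}, as in \cite{GM2}.

\section{Proof of Theorem \ref{main}}\label{s:proof}

By Lemma \ref{l:cut}, we may assume that the equation is uniformly elliptic. For item (2), we apply that lemma to both spheres at once. We will show that every $C^2$ sphere $\Sigma$ that satisfies the equation is congruent to its canonical example $\cS$. Items (1)--(3) then follow from Lemma \ref{l:mon} and Proposition \ref{p:can}.

\subsection{The case of entire graphs}
Assume that $\cS$ is of type (a), given by $x_3=h$. The level sets of $F=x_3-h$ foliate $M$ by solutions of \eqref{eq}, with unit normal $\eta=\bar\nabla F/|\bar\nabla F|$. Since $\Sigma$ might touch a leaf with the opposite orientation, we use a degree argument rather than the maximum principle.

Let $x\in\Sigma$ be a point where $N=\eta$. Near $x$, $\Sigma$ is an upwards oriented graph $x_3=h+w$, and $F|_\Sigma=w$. Take a complex affine coordinate $z$ in which the induced metric is Euclidean at $x$. Subtract the equations satisfied by $h+w$ and by $h$. They do not involve the height, and they are Lipschitz in the gradient. So (E) gives, near $x$,
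\[
|w_{z\bar z}|\le\mu'|w_{zz}|+C|w_z|,\qquad\mu'<1 .
\]
Apply Lemma \ref{l:BN} to $w_z$, which is the conjugate of $\nabla w/2$. Either $N=\eta$ near $x$, or $x$ is an isolated critical point of $F|_\Sigma$ of negative index. The points of the first kind form an open and closed set. Hence either $\Sigma$ covers a leaf, or all points with $N=\eta$ are of the second kind.

Suppose that $\cS$ is a slice. After a half-turn if necessary, $N=\eta$ at some extremum of $F|_\Sigma$. An isolated extremum has index $1$. So $\Sigma$ covers a slice, and is therefore equal to it.

Suppose that $\kappa\le0$. The leaves are not compact, so $\Sigma$ covers none of them. As $M$ is contractible, $\eta$ is the third vector of a global positive orthonormal frame. In this frame $N$ is a map $\Sigma\to\Sp^2$ that pulls $T\Sp^2$ back to $T\Sigma$. So it has degree $1$. Its local degree at a preimage of the north pole is the index of the tangent part of $\eta$, which is negative. This contradiction shows that no sphere exists.

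\subsection{The remaining cases}
Assume that $\cS$ is of type (b) or (c). Extend $A$ to $[0,\pi]$ by $A(\pi-\theta)=A(\theta)$. On each oriented tangent plane of $M$, let $A$ denote the endomorphism with matrix $A(\theta)$ in the frame $(e_1,e_2)$, or $\alpha\,{\rm Id}$ if $T=0$. It is admissible and $\cG$-invariant, and it is the shape operator of $\cS$. It depends on the plane in a locally Lipschitz way, also at $T=0$, because $|A^0(\theta)|\le C\sin\theta$.

We claim that $\sigma:=S-A$ vanishes on $\Sigma$. The first inequality in \eqref{hyp} is Lemma \ref{l:ell}(2). Since $A$ is Lipschitz on $\Sigma$, equation \eqref{cod} shows that $d^\nabla\sigma$ is bounded. It remains to estimate it.

For a tangent vector $v$, put
\[
\cA_\theta(v)=\langle v,e_1\rangle A'(\theta)+\langle v,e_2\rangle\cot\theta\,[J,A(\theta)] .
\]
Then $|\cA_\theta(v)|\le C|v|$, uniformly in $\theta$. By \eqref{frame}, on any $C^2$ surface
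\begin{equation}\label{dA}
\nabla_XA=\cA_\theta(SX-\tau JX)\qquad\text{a.e. on }\{T\ne0\}.
\end{equation}
Here $A'$ may be redefined arbitrarily on a null set of angles, because $d\theta=0$ almost everywhere on the preimage of such a set.

On $\cS^+$ and on its image under a half-turn, $S=A$ and $\theta$ is a submersion away from the axis. So \eqref{cod} and \eqref{dA} give, for almost every $\theta\in(0,\pi)$,
\begin{equation}\label{model}
\cA_\theta(Ae_1-\tau Je_1)\,e_2-\cA_\theta(Ae_2-\tau Je_2)\,e_1=-4\delta\sin\theta\cos\theta\;e_2 .
\end{equation}
At each exceptional angle, redefine $A'$ as a limit of its values along a sequence of non-exceptional angles. Then \eqref{model} holds for all $\theta\in(0,\pi)$, and $A'$ keeps its bound.

On $\Sigma$, the right-hand side of \eqref{model} is $d^\nabla S(e_1,e_2)$. Using \eqref{dA} we obtain
\[
d^\nabla\sigma(e_1,e_2)=-\cA_\theta(\sigma e_1)\,e_2+\cA_\theta(\sigma e_2)\,e_1\qquad\text{a.e. on }\{T\ne0\}.
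\]
On the set $\{T=0\}$ we have $A=\alpha\,{\rm Id}$. So $\nabla A=0$ almost everywhere on it, and $d^\nabla\sigma=0$ almost everywhere on it by \eqref{cod}. Hence \eqref{hyp} holds, and Proposition \ref{p:van} gives $S=A$ on $\Sigma$.

For a local graph $w$, the condition $S=A$ is a system $D^2w=\Psi(x,w,Dw)$ with $\Psi$ locally Lipschitz. By Gronwall's inequality along rays, two such surfaces that share an oriented tangent plane agree near the point of contact.

The angle function of $\Sigma$ is not identically zero, since $T$ must vanish somewhere on a sphere. That of $\cS$ takes all values in $(0,1]$. So, after applying an element of $\cG$, we may assume that $\Sigma$ and $\cS$ share an oriented tangent plane. Consider the pairs in $\Sigma\times\cS$ with the same position and the same normal. They form a non-empty closed set. By the local uniqueness just proved, this set is a complete surface, and both projections are local isometries on it. So each of its components covers both $\Sigma$ and $\cS$. Both are simply connected, and hence $\Sigma$ is a reparametrization of $\cS$. In particular $\cS$ is compact, and so of type (c).

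\subsection{Embeddedness}
Let $\cS$ be of type (c), and suppose that $y\neq0$ on $(0,s_*)$. Then $h$ is strictly monotonic by \eqref{T}, so the two halves of $\cS$ lie on opposite sides of a level of $x_3$. If $\tau=0$ or $\kappa\le0$, the coordinate model embeds in $M$, and so $\cS$ is embedded.

When $\tau=0$, we have $y^2=1-\nu^2>0$. When $H$ has no zeros, $y=pu$ has the sign of $H$ for small $s$. At a first zero of $y$ we would have $k_2=0$ and $y'=2H\nu$, which has the wrong sign. This proves item (4), and completes the proof of Theorems \ref{main} and \ref{t:P}.\qed

\begin{remark}\label{r:emb}
If $\tau\ne0$ and $\kappa\le0$, there are non-embedded spheres with $H=\phi(\nu^2)$. So the embeddedness assertion in \cite[Theorem 1.6(3)]{GM2} also needs a restriction.

To construct one, start with a graph on which $-y(p)$ is a small non-negative bump function supported in an interval $(0,p_1)$. Then $D=(1+\delta p^2)(y\,dy/dp+\tau^2p)>0$, and the graph descends from height $0$ to a negative height. Continue it by \eqref{ode}, prescribing a smooth $k_1(s)\ge0$ that rises quickly to a large constant $K$. Then $\nu'<0$, and $\nu$ reaches $0$ within a length $O(1/K)$, at a height $h_*<0$. A half-turn closes the surface to a smooth sphere. Since $\nu'<0$ away from the poles and $H$ is symmetric, Whitney's theorem on even functions \cite{Wh} gives $H=\phi(\nu^2)$ with $\phi$ smooth. The first half starts above the height $h_*$ and reaches its boundary from below. So it crosses that height at a smaller radius, and there it meets the second half.
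\end{remark}

\subsection{Proof of Theorem \ref{t:ns}}
Recall that $\kappa_{1,2}=H\pm|q|$. On the convex hull of the values taken by $(\kappa_1,\kappa_2,\nu^2)$ on the sphere $\Sigma$, the derivatives of $W$ are bounded, and $W_{k_1},W_{k_2}$ are bounded away from zero. By the mean value theorem there are $\mu<1$ and $C$ such that
\[
|H(x)-H(x')|\le\mu\,\big||q(x)|-|q(x')|\big|+C\,|\nu(x)^2-\nu(x')^2|\qquad\text{for all }x,x'\in\Sigma .
\]
So $\Sigma$ satisfies \eqref{eq} for
\[
\Phi(T,\nu,q)=\min_{x\in\Sigma}\Big\{H(x)+\mu\,\big||q|-|q(x)|\big|+C\,|\nu^2-\nu(x)^2|\Big\}.
\]
This function is Lipschitz and satisfies (I) and (E), so Theorem \ref{main} applies.\qed

\section{Existence of Weingarten spheres}\label{s:ex}

We prove Theorem \ref{t:ex}. The equation is now uniformly elliptic, so by Section \ref{s:proof} a sphere exists exactly when $\cS$ is compact.

\smallskip
\emph{Type {\rm(b)} does not occur.} Here $c$ is a smooth function of $\nu^2$. So the error term in \eqref{Zp} is $O(\nu|D|)$. In Case 2 of Proposition \ref{p:can}, this and \eqref{E} give $Z'\ge\nu(\ep-C'Z)$ on $[s_0,s_*)$. Hence $Z$ and $-\nu'$ are bounded below by a positive constant, and $s_*<\infty$.

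For $\kappa>0$, it follows that $\cS$ is a slice or is of type (c), so it is a sphere. From now on $\kappa\le0$, and so $\delta\le0$. Put $Q=\delta(1-\nu^2)+\tau^2$, so that $P=c^2+4Q$. Expanding \eqref{Z}, we get the identity
\begin{equation}\label{BQ}
B^2+4y^2Q=(1-\nu^2)^2(1+\delta p^2)^2/p^2\qquad\text{on }\mathcal P .
\end{equation}
Also, $P(1)=c(1)^2+4\tau^2$ vanishes exactly when $\alpha=\tau=0$, and then $\cS$ is of type (a). So we may assume $(\alpha,\tau)\ne(0,0)$ and $P(1)>0$.

\smallskip
\emph{Type {\rm(c)} implies $P>0$.} Suppose that $P(\nu)\le0$ for some $\nu\in[0,1)$. Then $Q\le0$. Consider the point of the profile curve of $\cS$ with this angle. There $Z\ge0$, by Lemmas \ref{l:DZ} and \ref{l:mon}. Since $1/p>-\delta p$, we have $B>-2pQ\ge0$. Hence $yc\ge B>0$, and \eqref{BQ} gives $y^2P\ge B^2+4y^2Q>0$. This is a contradiction.

\smallskip
\emph{Type {\rm(a)} implies that $P$ has a zero.} We have $s_*=\infty$, because $\int dp/(1+\delta p^2)$ diverges at $p_*$. As $s\to\infty$, $\nu$ decreases to some $\nu_\infty<1$. Then $y$ converges by \eqref{T}, and so does $Z$. Since $D=-\nu'$ is integrable, Lemma \ref{l:DZ} gives $Z\to0$. We show that $P(\nu_\infty)=0$.

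If $\delta=0$, then $\kappa=\tau=0$, $B\to0$ and $y^2\to1-\nu_\infty^2>0$. So $c(\nu_\infty)=0$, and $P(\nu_\infty)=0$.

If $\delta<0$, then $1+\delta p^2\to0$, and \eqref{BQ} gives $y^2P\to0$. It remains to consider the case $y\to0$. Then $Q=\delta y^2+\tau^2(1+\delta p^2)\to0$, so $P(\nu_\infty)=c(\nu_\infty)^2$. In \eqref{S}, $k_2\to0$ and the off-diagonal entry tends to $\tau$. By the definition of $c$, this forces $k_1\to c(\nu_\infty)$. On the other hand, the bounded function $\vartheta=\arctan(y/\nu)$ satisfies
\[
\vartheta'=k_1+\tau^2py\,\frac{1+\delta p^2}{1-\tau^2p^2},
\]
and the last quotient lies in $(0,1]$ because $\kappa\le0$. So $\vartheta'\to c(\nu_\infty)$, which must be zero. This proves Theorem \ref{t:ex}.\qed

\section{Non-rotational spheres in $\Sp^2\times\R$}\label{s:cex}

We prove Theorem \ref{t:cex} by bifurcation from rotational spheres whose profile curve has a loop. The reduction is the usual one at a simple eigenvalue \cite{CR}, with an extra parameter to account for vertical translations.

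\subsection{A family of rotational spheres}
Let $(r,\varphi)$ be geodesic polar coordinates on the unit sphere, and let $h$ be the height. Fix a smooth, even, $2\pi$-periodic function $g\ge0$ that vanishes on $[-2\pi/3,2\pi/3]$ and has $\int_0^\pi g(t)\cos t\,dt=-\pi/2$. For $0<\ep<1$, consider the curve
\[
r(\vartheta)=\frac\pi2+\int_0^\vartheta(\ep+g(t))\cos t\,dt,\qquad h(\vartheta)=\int_0^\vartheta(\ep+g(t))\sin t\,dt,\qquad|\vartheta|\le\pi .
\]
It runs from the axis $r=\pi$ to the axis $r=0$, with $0<r<\pi$ in between. At each end, the signed distance to the axis is odd and $h$ is even. So it generates a smooth immersed sphere $\Sigma_\ep$. For the normal $N=-\sin\vartheta\,\partial_r+\cos\vartheta\,\partial_h$,
\[
\nu=\cos\vartheta,\qquad2H=\frac1{\ep+g}+\sin\vartheta\cot r .
\]
Thus $H$ is a smooth, even, $2\pi$-periodic function of $\vartheta$. By \cite{Wh}, $H=\phi_\ep(\nu)$ with $\phi_\ep$ smooth on $[-1,1]$, and depending smoothly on $\ep$. Since $\sin\vartheta\cot r\ge-\tan\ep$, we can fix $\ep_0$ such that $\phi_\ep>0$ for all $\ep\le\ep_0$.

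\subsection{The linearized operator}
The linearization of $2H-2\phi_\ep(\nu)$ under normal variations of $\Sigma_\ep$ is
\[
L_\ep u=\Delta u+2\phi_\ep'(\nu)\langle T,\nabla u\rangle+(|S|^2+1-\nu^2)u .
\]
By rotational symmetry, $2\phi'_\ep(\nu)T=\nabla\omega$ for a smooth function $\omega$. So $L_\ep$ is self-adjoint for the inner product $(\cdot,\cdot)_\ep$ of $L^2(e^\omega dA)$. Vertical translations give $L_\ep\nu=0$. On each Fourier mode in $\varphi$, the eigenvalue equation is a second order ODE whose solutions regular at a given pole form a line. So the eigenvalues on each mode are simple.

Let $\lambda_m(\ep)$ be the lowest eigenvalue of $-L_\ep$ on functions of the form $f(\vartheta)\cos m\varphi$, and let $w_\ep$ be its normalized eigenfunction. Both depend continuously on $\ep$. The number $m$ enters only through the potential $m^2/\sin^2r$. Hence $\lambda_m$ is strictly increasing in $m$, and $\lambda_m(\ep_0)>0$ for all large $m$. Fix such an $m\ge3$.

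On the region $|\vartheta|\le2\pi/3$, the arc length element of the profile curve is $\ep\,d\vartheta$. There
\[
r=\pi/2+\ep\sin\vartheta,\qquad|S|^2\ge\ep^{-2},\qquad2\phi_\ep(\nu)=\ep^{-1}-\sin\vartheta\tan(\ep\sin\vartheta),
\]
and in particular $\phi'_\ep(\nu)=O(\ep)$. So the density $e^\omega\sin r$ is constant on this region, up to a factor $1+o(1)$ as $\ep\to0$. Take as test function $\cos(3\vartheta/4)\cos m\varphi$ on this region, extended by zero. It gives
\[
\lambda_m(\ep)\le\ep^{-2}\big(\tfrac9{16}-1+o(1)\big)<0\qquad\text{for small }\ep .
\]
Therefore $\lambda_m$ vanishes on a compact interval $I\subset(0,\ep_0)$, possibly a point, such that $\lambda_m$ takes both signs in every neighborhood of $I$.

Let $\Gamma$ be the group generated by $\varphi\mapsto\varphi+2\pi/m$ and $\varphi\mapsto-\varphi$. For $\ep\in I$, the $\Gamma$-invariant kernel of $L_\ep$ is spanned by $\nu$ and $w_\ep$. Indeed, these span the kernel on the modes $0$ and $m$, and $\lambda_{jm}>\lambda_m=0$ for $j\ge2$.

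\subsection{Bifurcation}
For a small $\Gamma$-invariant function $u\in C^{2,1/2}(\Sp^2)$, let $H_u$ and $\nu_u$ be the mean curvature and the angle function of the normal graph of $u$ over $\Sigma_\ep$. Consider the system
\[
2H_u-2\phi_\ep(\nu_u)=b\,\nu_u+d\,w_\ep,\qquad(u,\nu)_\ep=0,\qquad(u,w_\ep)_\ep=t,
\]
in the unknowns $u$ and $b,d\in\R$. For $t=0$ it has the zero solution. Its linearization there is an isomorphism when $\ep\in I$, by self-adjointness and the description of the kernel.

By the implicit function theorem and the compactness of $I$, there is a solution $(u,b,d)(\ep,t)$ for all $\ep$ in a neighborhood of $I$ and all small $t$. It is continuous, and differentiable in $t$. Its $t$-derivative at $t=0$ is $(w_\ep,0,-\lambda_m(\ep))$, since this triple solves the linearized system. So
\[
d(\ep,t)=-\lambda_m(\ep)\,t+o(t).
\]
Choose two values of $\ep$ near $I$ at which $\lambda_m$ has opposite signs. For small $t\ne0$, $d(\cdot,t)$ also has opposite signs at these values, so it vanishes at some intermediate $\ep$. The corresponding graph $\Sigma$ is a $\Gamma$-invariant immersed sphere with
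\[
H=\phi(\nu),\qquad\phi(\nu):=\phi_\ep(\nu)+b\nu/2 .
\]
The function $\phi$ is positive for small $t$, and $\Sigma$ is smooth by elliptic regularity.

Finally, the Killing fields in $\mathfrak{so}(3)$ that are tangent to $\Sigma$ form a $\Gamma$-invariant subalgebra. Since $m\ge3$, the only non-zero invariant subspace that does not contain $\partial_\varphi$ is the plane orthogonal to it, and this plane is not a subalgebra. So if $\Sigma$ were rotational, $\partial_\varphi$ would be tangent to it. Then $u$ would not depend on $\varphi$, contrary to $(u,w_\ep)_\ep=t\ne0$. This proves Theorem \ref{t:cex}.\qed

\begin{thebibliography}{GWZ}

\bibitem[AR1]{AR1} U. Abresch, H. Rosenberg, A Hopf differential for constant mean curvature surfaces in $\Sp^2\times\R$ and $\Hy^2\times\R$, \emph{Acta Math.} {\bf 193} (2004), 141--174.

\bibitem[AR2]{AR2} U. Abresch, H. Rosenberg, Generalized Hopf differentials, \emph{Mat. Contemp.} {\bf 28} (2005), 1--28.

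\bibitem[AIM]{AIM} K. Astala, T. Iwaniec, G. Martin, \emph{Elliptic partial differential equations and quasiconformal mappings in the plane}, Princeton University Press, 2009.

\bibitem[BN]{BN} L. Bers, L. Nirenberg, On a representation theorem for linear elliptic systems with discontinuous coefficients and its applications, \emph{Convegno Internazionale sulle Equazioni Lineari alle Derivate Parziali} (Trieste, 1954), Cremonese, Rome, 1955, 111--140.

\bibitem[B1]{B1} A. Bueno, A Delaunay-type classification result for prescribed mean curvature surfaces in $\mathbb{M}^2(\kappa)\times\R$, arXiv:1807.10040.

\bibitem[B2]{B2} A. Bueno, Delaunay surfaces of prescribed mean curvature in ${\rm Nil}_3$ and $\widetilde{SL_2}(\R)$, arXiv:2003.13018.

\bibitem[Ch]{Ch} S.S. Chern, On special $W$-surfaces, \emph{Proc. Amer. Math. Soc.} {\bf 6} (1955), 783--786.

\bibitem[CR]{CR} M.G. Crandall, P.H. Rabinowitz, Bifurcation from simple eigenvalues, \emph{J. Funct. Anal.} {\bf 8} (1971), 321--340.

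\bibitem[D]{D} B. Daniel, Isometric immersions into $3$-dimensional homogeneous manifolds, \emph{Comment. Math. Helv.} {\bf 82} (2007), 87--131.

\bibitem[EGR]{EGR} J.M. Espinar, J.A. G\'alvez, H. Rosenberg, Complete surfaces with positive extrinsic curvature in product spaces, \emph{Comment. Math. Helv.} {\bf 84} (2009), 351--386.

\bibitem[GM1]{GM1} J.A. G\'alvez, P. Mira, Uniqueness of immersed spheres in three-manifolds, \emph{J. Differential Geom.} {\bf 116} (2020), 459--480.

\bibitem[GM2]{GM2} J.A. G\'alvez, P. Mira, Rotational symmetry of Weingarten spheres in homogeneous three-manifolds, arXiv:1807.09654. Our references are to the version of July 2018.

\bibitem[GMT]{GMT} J.A. G\'alvez, P. Mira, M.P. Tassi, A quasiconformal Hopf soap bubble theorem, arXiv:2103.12665.

\bibitem[GWZ]{GWZ} P. Guan, Z. Wang, X. Zhang, A proof of the Alexandrov's uniqueness theorem for convex surfaces in $\R^3$, arXiv:1305.0077.

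\bibitem[HW]{HW} P. Hartman, A. Wintner, Umbilical points and $W$-surfaces, \emph{Amer. J. Math.} {\bf 76} (1954), 502--508.

\bibitem[HLS]{HLS} H. Hofer, V. Lizan, J.-C. Sikorav, On genericity for holomorphic curves in four-dimensional almost-complex manifolds, \emph{J. Geom. Anal.} {\bf 7} (1997), 149--159.

\bibitem[Ho]{Ho} H. Hopf, \"Uber Fl\"achen mit einer Relation zwischen den Hauptkr\"ummungen, \emph{Math. Nachr.} {\bf 4} (1951), 232--249.

\bibitem[K]{K} T. Kato, \emph{Perturbation theory for linear operators}, Springer, 1966.

\bibitem[Wh]{Wh} H. Whitney, Differentiable even functions, \emph{Duke Math. J.} {\bf 10} (1943), 159--160.

\end{thebibliography}

\end{document}
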